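\documentclass[a4paper,12pt,reqno,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ov}{\overline}
\newcommand{\Qalg}{\ov\Q}
\newcommand{\Ga}{\Gamma}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Nm}{N}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\defterm}[1]{\textbf{#1}}

\newtheorem{lemma}{Lemma}[section]
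\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}{Corollary}[introtheorem]
\numberwithin{equation}{section}

\title[Finiteness theorems for CM varieties of arbitrary dimension]{Finiteness theorems for varieties of CM type of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider smooth projective varieties of CM type over number fields of degree $d$, with no restriction on their dimension or Betti numbers. Here CM type includes the Mumford--Tate conjecture, which is automatic for abelian motives. When $h^{2,0}$ is fixed, we show that the transcendental part of $H^2$ has rank $O(\log 2d)$ and belongs to a finite set of integral Hodge structures. A similar statement holds in every cohomological degree. We deduce the analogues of the conjectures of Shafarevich and V\'arilly-Alvarado for CM surfaces of any given geometric genus. We also show that only finitely many CM fields are Hodge endomorphism fields of hyperk\"ahler varieties with $b_2>3$ over number fields of given degree. The proofs combine the recent zero-free half-plane for Dedekind zeta functions with a linear programming bound for elements of small height in CM fields.
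\end{abstract}

\maketitle

\section{Introduction}

Orr and Skorobogatov \cite{OS} proved that CM abelian varieties of given dimension, and CM K3 surfaces, have only finitely many geometric isomorphism classes over number fields of given degree. Fu, Li, Takamatsu and Zou \cite{FLTZ} treated hyperk\"ahler varieties of a fixed deformation type. Both papers place the varieties in one Shimura variety of abelian type and apply Tsimerman's lower bound for Galois orbits \cite{Tsi}. This requires the motive to come from an abelian variety and its rank to be fixed in advance.

We remove both restrictions. The only invariant that has to be bounded is the \defterm{size} of the Hodge structure $H$, by which we mean
\[ P(H)=\sum_{p>q}(p-q)\,h^{p,q}. \]
The first cohomology group of an abelian variety of dimension $g$ has size $g$. The second cohomology group of any variety has size $2h^{2,0}$, however large $h^{1,1}$ may be.

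Our analytic input is the zero-free half-plane for Dedekind zeta functions obtained by Liu \cite{Liu}, following the work of OpenAI \cite{OAI}. It is stated below as Theorem~\ref{zero-free}. These papers are at present preprints, and Theorems A, B and C all depend on that statement.

The place of Tsimerman's inequality is taken by a theorem about algebraic Hecke characters. An infinity type $\mu$ of weight zero has a field of definition $E_\mu$ and a size $P(\mu)$; see Section~\ref{ssec:types}. We write $\rd(E)=\abs{\disc(E)}^{1/[E:\Q]}$ for the root discriminant of a number field, or of a product of number fields.

\begin{introtheorem}\label{ThmA}
There is an absolute constant $C$ with the following property. Let $\mu$ be a non-zero type of weight zero and size $P$. Suppose that a number field of degree $d$ has an algebraic Hecke character of type $\mu$ with values in $E=E_\mu$. Then
\[ [E:\Q]\leq C\,P^2\log(2P)\log(2Pd),\qquad \rd(E)\leq (2Pd)^{CP}. \]
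In particular, only finitely many types occur for given $P$ and $d$.
\end{introtheorem}

Thus for fixed $P$ the degree $d$ grows exponentially with $[E:\Q]$. Class field towers show that this rate is optimal; see the remark at the end of Section~\ref{sec:hecke}. Applied to the simplest types, the proof gives a statement about class groups.

\begin{introcorollary}\label{CorA1}
Let $E$ be a CM field, let $N$ be a positive integer, and let $h$ be the order of the subgroup of $N$-th powers in the class group of $E$. Then, for an absolute constant $C$,
\[ [E:\Q]\leq C\,N^2\log(2N)\log(2Nh),\qquad \rd(E)\leq(2Nh)^{CN}. \]
\end{introcorollary}

For $N=1$ this contains Stark's conjecture \cite{Sta} that there are finitely many CM fields of given class number, which Odlyzko \cite{Odl} proved under the generalised Riemann hypothesis (GRH). Also under GRH, Amoroso and Dvornicich \cite{AD} proved that the exponent of the class group of a CM field tends to infinity. This is the case $h=1$, in which their bound for the degree is better than ours.

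Now let $X$ be a smooth, projective and geometrically integral variety over a number field $k\subset\C$. Put $H=H^i(X_\C,\Z(\lfloor i/2\rfloor))/\mathrm{tors}$. Let $T^i(X)$ be the largest Hodge substructure of $H$ which contains no non-zero Hodge class. We say that $X$ is \defterm{of CM type in degree $i$} if the Mumford--Tate group of $H$ is commutative and the Mumford--Tate conjecture holds for $H$ at every prime. The second condition is expected always to hold. It follows from the first when $H$ is the realisation of an abelian motive \cite{Poh, DMOS}. This covers abelian varieties, Fermat hypersurfaces, surfaces dominated by products of curves and, in degree $2$, all hyperk\"ahler varieties with $b_2>3$ \cite{And}. Our main result is the following.

\begin{introtheorem}\label{ThmB}
Let $P$ and $d$ be positive integers. Consider all pairs $(X,i)$ such that $X$ is defined over a number field of degree at most $d$, is of CM type in degree~$i$, and has $H^i$ of size at most $P$. The integral Hodge structures $T^i(X)$ fall into finitely many isomorphism classes. Moreover, if $Z$ is the centre of the endomorphism algebra of $T^i(X)_\Q\neq0$, then
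\[ \rk T^i(X)\leq C\,P^3\log(2P)\log(2Pd),\qquad \rd(Z)\leq(2Pd)^{CP} \]
for an absolute constant $C$.
\end{introtheorem}

A complex abelian variety is determined by its first cohomology group, so the case $i=1$ recovers the finiteness theorem for abelian varieties in \cite{OS}. Some bound on the Hodge numbers is necessary, since all Fermat surfaces are defined over~$\Q$.

Shafarevich \cite{Sha} conjectured that K3 surfaces over number fields of given degree have finitely many N\'eron--Severi lattices. V\'arilly-Alvarado \cite{VA} conjectured a uniform bound for their Brauer groups. Both conjectures were proved for K3 surfaces of CM type in \cite{OS}. We obtain them for every geometric genus. Write $\ov X=X\times_k\Qalg$.

\begin{introcorollary}\label{CorB1}
Let $p_g$ and $d$ be positive integers. Let $X$ range over surfaces of geometric genus $p_g$ which are of CM type in degree $2$ and defined over number fields of degree $d$. Then the discriminant of the lattice $\NS(\ov X)/\mathrm{tors}$ is bounded. Only finitely many such lattices occur with $\ov X$ minimal.
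\end{introcorollary}

\begin{introcorollary}\label{CorB2}
Let $X$ be of CM type in degree $2$ over a number field $k$. The number of Galois invariant elements in the maximal divisible subgroup of $\Br(\ov X)$ is bounded in terms of $h^{2,0}(X)$ and $[k:\Q]$ alone.
\end{introcorollary}

It is not known whether the second Betti numbers of hyperk\"ahler varieties are bounded. Nevertheless, for those of CM type over number fields of degree $d$, the transcendental rank is $O(\log 2d)$ and the bound in Corollary~\ref{CorB2} depends only on $d$. Part of this survives when the Mumford--Tate group is not commutative. For a hyperk\"ahler variety $X$ the endomorphism algebra of $T^2(X)_\Q$ is a totally real field or a CM field, by Zarhin's theorem \cite{Zar}.

\begin{introtheorem}\label{ThmC}
Let $X$ be a hyperk\"ahler variety with $b_2>3$ over a number field of degree $d$. If the endomorphism algebra of the Hodge structure $T^2(X)_\Q$ is a CM field $E$, then $[E:\Q]\leq C\log(2d)$ and $\rd(E)\leq(2d)^C$ for an absolute constant $C$. Hence for each $d$ only finitely many CM fields occur, in all dimensions and deformation types together.
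\end{introtheorem}

We do not settle the conjectures of Shafarevich and V\'arilly-Alvarado for K3 surfaces which are not of CM type, and we say nothing about real multiplication.

The bound for the root discriminant in Theorem~\ref{ThmA} uses a familiar idea: a small prime of degree one produces a small generator of $E$. It goes back to Boyd and Kisilevsky \cite{BK} and Weinberger \cite{Wei}. Its combination with the pigeonhole principle is that of Ellenberg and Venkatesh \cite{EV}. For earlier finiteness results in fixed rank under GRH, see Greenberg's theorem reported in \cite[p.~384]{BFGR}, and \cite{Sch, UY}. The use of lower bounds for heights to control the degree of a CM field is due to Amoroso and Dvornicich \cite{AD}; see also \cite{Amo}. The new step is Proposition~\ref{packing}, which gives the exponential rate. We regard elements of small height and absolute value one as a code in a compact torus, and bound their number by Delsarte's method \cite{Del}. The test function is modelled on the proof by Navon and Samorodnitsky \cite{NS} of the first linear programming bound for binary codes.

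Section~\ref{sec:packing} contains this counting result. Theorem~\ref{ThmA} and Corollary~\ref{CorA1} are proved in Section~\ref{sec:hecke}; see Theorem~\ref{class-bound}. Theorem~\ref{ThmB} is proved in Section~\ref{sec:cm}. Its corollaries and Theorem~\ref{ThmC} are proved in Section~\ref{sec:appl}.

Throughout, number fields are subfields of $\Qalg\subset\C$. We put $\Ga=\Gal(\Qalg/\Q)$ and $\Ga_K=\Gal(\Qalg/K)$. The constants implied by $\ll$ and $O(\,\cdot\,)$ in the proofs are absolute. We often use the following consequence of $\log u\leq u/2a+\log 2a$, valid for real $a,b,u\geq1$:
\begin{equation}\label{eq:log}
u\leq a\log(bu)\quad\Longrightarrow\quad u\leq 2a\log(2ab).
\end{equation}

\section{Elements of small height in CM fields}\label{sec:packing}

Let $E$ be a CM field and let $E^1=\{\alpha\in E:\alpha\bar\alpha=1\}$. Every conjugate of an element of $E^1$ has absolute value one. For $\alpha\in E^\times$ let $D(\alpha)$ be the norm of the denominator of the ideal $(\alpha)$. If for each prime $p$ we choose a valuation $v_p$ of $\Qalg$ with $v_p(p)=1$, then
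\begin{equation}\label{eq:den}
\log D(\alpha)=\sum_p\ \sum_{\tau\in\Ga/\Ga_E}\max\bigl(0,-v_p(\tau\alpha)\bigr)\log p.
\end{equation}

\begin{lemma}\label{generator}
If $\alpha\in E^1$ generates $E$, then $\rd(E)\leq[E:\Q]\,D(\alpha)^2$.
\end{lemma}

\begin{proof}
Put $n=[E:\Q]$. The primitive minimal polynomial $f\in\Z[t]$ of $\alpha$ has leading coefficient $D(\alpha)$. Its discriminant is that of the order $\Z[\alpha]\cap\Z[\alpha^{-1}]$, so it is divisible by $\disc(E)$. The roots of $f$ lie on the unit circle. Hadamard's inequality for their Vandermonde determinant gives $\abs{\disc(f)}\leq n^nD(\alpha)^{2n-2}$.
\end{proof}

\begin{proposition}\label{packing}
Let $E$ be a CM field of degree $2m$, and let $L\geq0$. Let $A\subset E^1$ be a finite set such that $D(\alpha/\beta)\leq e^L$ for all $\alpha,\beta\in A$. If $s$ is an integer such that $1\leq s\leq m$ and $s(m-s+1)\geq(2L+6)^2$, then
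\[ \abs{A}\leq m\log(2m)\binom{m+1}{s}. \]
\end{proposition}

When $L=\eta m$ with $\eta$ small and $m$ large, one can take $s$ of order $\eta^2m$. The bound is then a small power of $e^L$, which is what we shall need.

\begin{proof}
Let $U\subset(\C^\times)^m$ be the product of the unit circles. Choose one embedding of $E$ from each complex conjugate pair. This defines a homomorphism $z\colon E^1\to U$. For functions on $U$ with absolutely convergent Fourier series, we write $f\succeq g$ if all Fourier coefficients of $f-g$ are non-negative. This relation is preserved under multiplication by a function which is $\succeq0$.

The hypothesis forces $m\geq2$, so $r=e^{-1/m}$ is at least $1/2$. Define
\[ \Phi(z)=-\sum_{j=1}^m\log\abs{1-rz_j}=\sum_{j=1}^m\sum_{l\geq1}\frac{r^l}{2l}\bigl(z_j^l+z_j^{-l}\bigr). \]
Then $\Phi\succeq\frac14\sum_j(z_j+z_j^{-1})$. Since $1-r\geq1/2m$, we have $\Phi(1)\leq m\log(2m)$.

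Let $\gamma$ be a quotient of two distinct elements of $A$. The product of $1-\gamma$ with the denominator ideal of $\gamma$ is a non-zero integral ideal. Therefore
\[ \prod_{j=1}^m\abs{1-z_j(\gamma)}^2=\Nm_{E/\Q}(1-\gamma)\geq e^{-L}. \]
For $\abs{u}=1$ we have $\abs{1-ru}^2=(1-r)^2+r\abs{1-u}^2\geq r\abs{1-u}^2$. It follows that
\begin{equation}\label{eq:sep}
\Phi(z(\gamma))\leq(L+1)/2.
\end{equation}

Put $t=m-s+1$, and let $e_j$ be the $j$-th elementary symmetric polynomial in $z_1,\dots,z_m$. By counting monomials we see that
\[ (z_1+\dots+z_m)\,e_{s-1}\succeq s\,e_s,\qquad (z_1^{-1}+\dots+z_m^{-1})\,e_s\succeq t\,e_{s-1}. \]
Hence the function $\varphi=\sqrt t\,e_{s-1}+\sqrt s\,e_s$ satisfies $\Phi\varphi\succeq\lambda\varphi$, where $\lambda=\sqrt{st}/4$. By hypothesis, $\lambda\geq(L+1)/2+1$. Consider
\[ G=(\Phi-\lambda+1)\,\varphi\bar\varphi. \]
We have $G\succeq\varphi\bar\varphi\succeq0$. In particular, the constant Fourier coefficient of $G$ is at least $\|\varphi\|^2$, the sum of the squares of the coefficients of $\varphi$. On the other hand, \eqref{eq:sep} shows that $G(z(\alpha/\beta))\leq0$ for distinct $\alpha,\beta\in A$. Summing over the characters $\chi$ of $U$, we obtain
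\[ \abs{A}^2\|\varphi\|^2\leq\sum_\chi\widehat G(\chi)\Bigl|\sum_{\alpha\in A}\chi(z(\alpha))\Bigr|^2=\sum_{\alpha,\beta\in A}G(z(\alpha/\beta))\leq\abs{A}\,\Phi(1)\,\varphi(1)^2. \]
The polynomial $\varphi$ has $\binom m{s-1}+\binom ms=\binom{m+1}s$ terms. So the Cauchy--Schwarz inequality gives $\varphi(1)^2\leq\binom{m+1}s\|\varphi\|^2$, and the proposition follows.
\end{proof}

\section{Finiteness theorem for algebraic Hecke characters}\label{sec:hecke}

\subsection{Small primes}

We use the following theorem.

\begin{theorem}[{\cite[Theorem~17.1]{Liu}}]\label{zero-free}
There is an absolute constant $\theta<1$ such that, for every number field $F$, the Dedekind zeta function $\zeta_F(s)$ has no zero with $\operatorname{Re}s>\theta$.
\end{theorem}

It enters only through the next lemma, whose deduction is standard.

\begin{lemma}\label{primes}
There is an absolute constant $C_0$ with the following property. Let $F$ be a number field and put $\cL=\log(3\abs{\disc(F)})$. If $x\geq(2\cL)^{C_0}$, then at least $\sqrt x$ rational primes $p\leq x$ lie below a prime $\fp$ of $F$ with $F_\fp=\Q_p$.
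\end{lemma}

\begin{proof}
We can assume that $\theta\geq1/2$. Put $\theta'=(1+\theta)/2$. Minkowski's theorem gives $[F:\Q]\ll\cL$. The partial fraction expansion of $\zeta_F'/\zeta_F$ and the bound for the number of zeros in a horizontal strip \cite[Lemmas 5.4 and 5.6]{LO}, together with Theorem~\ref{zero-free}, give
\[ \frac{\zeta_F'}{\zeta_F}(s)+\frac1{s-1}\ll\cL\log(\abs{\operatorname{Im}s}+2)\qquad(\theta'\leq\operatorname{Re}s\leq2). \]
Integrate $-\zeta'_F/\zeta_F$ against $x^s/s(s+1)$ and move the line of integration from $\operatorname{Re}s=2$ to $\operatorname{Re}s=\theta'$. With $\Lambda$ the von Mangoldt function of $F$, we get
\[ \sum_{\Nm\fa\leq x}\Lambda(\fa)\Bigl(1-\frac{\Nm\fa}x\Bigr)=\frac x2+O(\cL x^{\theta'}). \]
The ideals above any one rational prime contribute at most $[F:\Q]\log x$. At most $2\cL$ primes ramify in $F$. An unramified prime $p>\sqrt x$ contributes only if it is one of the primes we wish to count. If $y$ is the number of these, then
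\[ x\ll(y+\sqrt x+\cL)\,\cL\log x+\cL x^{\theta'}. \]
This implies $y\geq\sqrt x$ when $C_0$ is large enough.
\end{proof}

\subsection{Types}\label{ssec:types}

A \defterm{type of weight $w$} is a locally constant function $\nu\colon\Ga\to\Z$ such that $\nu(\sigma)+\nu(c\sigma)=w$ for all $\sigma\in\Ga$ and all conjugates $c$ of complex conjugation. The group $\Ga$ acts on types by $(\tau\nu)(\sigma)=\nu(\tau^{-1}\sigma)$. Let $E_\nu$ be the fixed field of the stabiliser of $\nu$. The \defterm{reflex field} $F_\nu$ is the fixed field of the stabiliser of $\nu$ under right translation.

Let $\mu$ be a non-zero type of weight zero. Every complex conjugation acts on the orbit of $\mu$ as multiplication by $-1$, so $E=E_\mu$ is a CM field. The \defterm{size} of $\mu$ is
\[ P(\mu)=\sum_{\tau\in\Ga/\Ga_E}\max(0,\mu(\tau^{-1}))=[E:\Q]\int_\Ga\max(0,\mu), \]
where $\Ga$ has total measure one. Note that $P(-\mu)=P(\mu)$.

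For a number field $K\supset F_\nu$ and $a\in K^\times$ put
\[ a^\nu=\prod_{\sigma\in\Ga/\Ga_K}\sigma(a)^{\nu(\sigma)}. \]
We have $\tau(a^\nu)=a^{\tau\nu}$, so this formula defines a morphism of $\Q$-tori from $K^\times$ to $E_\nu^\times$. It therefore takes a fractional ideal $\fa$ of $K$ to a fractional ideal $\fa^\nu$ of $E_\nu$. Suppose that $\fp$ is a prime of $K$ with $K_\fp=\Q_p$, and let $v$ be a valuation of $\Qalg$ above $\fp$ with $v(p)=1$. The inclusion is the only embedding $\sigma$ of $K$ for which $v\circ\sigma$ lies above $\fp$. Hence
\begin{equation}\label{eq:val}
v\bigl(\tau(\fp^\nu)\bigr)=\nu(\tau^{-1})\qquad\text{for all }\tau\in\Ga.
\end{equation}

An \defterm{algebraic Hecke character} of $K$ of type $\nu$ is a homomorphism $\psi$ from the group of fractional ideals prime to some modulus $\ff$ to $\Qalg^\times$, such that $\psi((a))=a^\nu$ for totally positive $a\equiv1\bmod\ff$. Such characters exist for every $K\supset F_\nu$ \cite[Chapter~0]{Scha}. A power of any ideal $\fa$ prime to $\ff$ has such a generator $a$. So $\psi(\fa)$ generates $\fa^\nu$, and has absolute value one if the weight is zero.

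Let $\mu\neq0$ have weight zero, and put $E=E_\mu$ and $F=F_\mu$. Let $I_\mu$ be the group of fractional ideals $\fa$ of $F$ such that $\fa^\mu$ has a generator in $E^1$. It contains the principal ideals. We write $h(\mu)$ for its index in the group of all fractional ideals of $F$.

\begin{lemma}\label{cft}
If $K$ has an algebraic Hecke character of type $\mu$ with values in $E$, then $h(\mu)\leq[K:F]$.
\end{lemma}

\begin{proof}
The value of the character at $\fb$ lies in $E^1$ and generates $(\Nm_{K/F}\fb)^\mu$. Thus the image of $I_\mu$ in $\Cl(F)$ contains $\Nm_{K/F}\Cl(K)$. By class field theory the latter has index at most $[K:F]$.
\end{proof}

\begin{lemma}\label{reflex}
We have $\rd(F)\leq\rd(E)^{P(\mu)}$.
\end{lemma}

\begin{proof}
The function $\mu$ is determined by its positive part. This is supported on at most $P(\mu)$ cosets $\Ga_E\sigma_j$ and is constant on each. Right translation by an element of $\bigcap_j\sigma_j^{-1}\Ga_E\sigma_j$ preserves each coset. Hence $F$ lies in the compositum of the fields $\sigma_j^{-1}(E)$. The root discriminant of a compositum is at most the product of the root discriminants, and it does not increase on passing to a subfield.
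\end{proof}

\subsection{Proof of Theorem~\ref{ThmA}}

By Lemma~\ref{cft}, the inequalities of Theorem~\ref{ThmA} follow from the next theorem. They leave finitely many fields $E$, by Hermite's theorem. For each of them there are finitely many $\mu$, because $\mu$ is a function on $\Ga_E\backslash\Ga$ bounded by $P$.

\begin{theorem}\label{class-bound}
Let $\mu$ be a non-zero type of weight zero and size $P$. Put $E=E_\mu$, $F=F_\mu$ and $B=2P\,h(\mu)\,[F:\Q]$. Then
\[ [E:\Q]\ll P^2\log(2P)\log B,\qquad \log\rd(E)\ll P\log B. \]
\end{theorem}

\begin{proof}
Write $h=h(\mu)$, $n=2m=[E:\Q]$ and $\rho=\log(3\rd(E))$. By Lemma~\ref{reflex} we have $\log(3\abs{\disc(F)})\leq[F:\Q]P\rho$. Therefore we can choose $x_0\geq4h^2$ with
\begin{equation}\label{eq:x0}
\log x_0\ll\log(B\rho)
\end{equation}
such that Lemma~\ref{primes} applies to $F$ for all $x\geq x_0$.

\smallskip\noindent\emph{Step 1. For each $x\geq x_0$ there is a finite set $A_x\subset E^1$ with $\abs{A_x}\geq\sqrt x/h\geq2$, such that every quotient $\gamma$ of two distinct elements of $A_x$ generates $E$ and has $D(\gamma)\leq x^{2P}$.}

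Choose one prime $\fp$ with $F_\fp=\Q_p$ above each $p$ given by Lemma~\ref{primes}. At least $\sqrt x/h$ of these lie in one coset of $I_\mu$. Fix one of them, $\fp_0$. For each chosen $\fp$ in this coset, let $\alpha_\fp\in E^1$ be a generator of $(\fp\fp_0^{-1})^\mu$. We take $A_x$ to be the set of the $\alpha_\fp$.

Let $\fp$ and $\fq$ be two of these primes, lying above $p\neq q$. The element $\gamma=\alpha_\fp/\alpha_\fq$ generates $(\fp\fq^{-1})^\mu$. By \eqref{eq:den} and \eqref{eq:val} we have $D(\gamma)=(pq)^P$. In particular $\gamma\neq1$, so the $\alpha_\fp$ are distinct. Suppose that $\sigma\in\Ga$ fixes $\gamma$, and let $v$ be a valuation above $\fp$ as in \eqref{eq:val}. For every $\tau\in\Ga$ we have
\[ \mu(\sigma^{-1}\tau^{-1})=v(\tau\sigma\gamma)=v(\tau\gamma)=\mu(\tau^{-1}). \]
So $\sigma\mu=\mu$, that is, $\sigma\in\Ga_E$. Thus $\gamma$ generates $E$.

\smallskip\noindent\emph{Step 2. The root discriminant.}
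Step 1 with $x=x_0$ and Lemma~\ref{generator} give $\rd(E)\leq nx_0^{4P}$. By \eqref{eq:x0} we get $\rho\ll P\log(nB\rho)$. Now \eqref{eq:log} and \eqref{eq:x0} imply
\begin{equation}\label{eq:rho}
\rho\ll P\log(nB),\qquad\log x_0\ll\log(nB).
\end{equation}

\smallskip\noindent\emph{Step 3. The degree.}
Put $\delta=\varepsilon^2(P\log2P)^{-2}$. Here $\varepsilon>0$ is an absolute constant, small enough that for all $P\geq1$ we have
\[ \delta\leq\tfrac14,\qquad\sqrt\delta\,\log(6/\delta)\leq\frac1{48P}. \]
Define $x$ by $\log x=m\sqrt\delta/12P$. We claim that
\begin{equation}\label{eq:claim}
\log x\ll\log(nB).
\end{equation}
By \eqref{eq:rho} we may assume that $x\geq x_0$ and $\log x\geq2$. Then $m\sqrt\delta\geq24$. Put $L=2P\log x=m\sqrt\delta/6$ and $s=\lceil\delta m\rceil$. We have
\[ s(m-s+1)\geq\tfrac34\delta m^2\geq\bigl(\tfrac7{12}m\sqrt\delta\bigr)^2\geq(2L+6)^2, \]
so Proposition~\ref{packing} applies to $A_x$. Since
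\[ \binom{m+1}s\leq\Bigl(\frac{e(m+1)}s\Bigr)^s\leq(6/\delta)^{\delta m+1}, \]
it yields
\[ \tfrac12\log x-\log h\leq2\log n+\log(6/\delta)+\delta m\log(6/\delta). \]
By the choice of $\delta$, the last term is at most $m\sqrt\delta/48P=\frac14\log x$. Both $\log h$ and $\log(6/\delta)$ are $O(\log B)$. This proves \eqref{eq:claim}.

By the definition of $x$, inequality \eqref{eq:claim} says that $n\ll P^2\log(2P)\log(nB)$. The bound for $n$ follows from \eqref{eq:log}. In particular $\log n\ll\log B$, so \eqref{eq:rho} gives the bound for $\rd(E)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorA1}]
Let $\mu(\sigma)$ be $N$ if $\sigma|_E$ is the identity, $-N$ if $\sigma|_E$ is complex conjugation, and $0$ otherwise. Then $E_\mu=F_\mu=E$, $P(\mu)=N$ and $\fa^\mu=(\fa/\bar\fa)^N$. If $\fa^N=(\beta)$, then $\beta/\bar\beta$ generates $\fa^\mu$. So $h(\mu)\leq h$ and $B\leq2Nh[E:\Q]$. Apply Theorem~\ref{class-bound} and \eqref{eq:log}.
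\end{proof}

\noindent{\bf Remark.} The factor $\log(2Pd)$ in Theorem~\ref{ThmA} cannot be replaced by $o(\log d)$, even for $P=1$. By the Golod--Shafarevich theorem there are totally real fields of arbitrarily large degree and bounded root discriminant. Adjoining $\sqrt{-1}$ gives CM fields $E$ of arbitrarily large degree $n$ with $\abs{\disc(E)}=e^{O(n)}$, hence with class number $e^{O(n)}$. Let $K$ be the ray class field of $E$ modulo $3$, so that $[K:\Q]=e^{O(n)}$. For an ideal $\fb$ of $K$ prime to $3$ write $\Nm_{K/E}\fb=(\beta)$ with $\beta\equiv1\bmod3$. The quotient $\beta/\bar\beta$ is independent of the choice of $\beta$, because a root of unity congruent to $1$ modulo $3$ is trivial. It defines an algebraic Hecke character of $K$ with values in $E$, whose type $\mu$ has size $1$ and $E_\mu=E$.

\section{Finiteness theorem for varieties of CM type}\label{sec:cm}

In this section $X$ is defined over a number field $k$ of degree at most $d$, is of CM type in degree $i$, and has $H^i$ of size at most $P$. The Hodge structure $H$ of the introduction has weight $w\in\{0,1\}$. Put $T=T^i(X)$ and $r=\rk T$. We may assume that $r>0$. We identify $V_\ell=H\otimes\Q_\ell$ with \'etale cohomology.

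\subsection{The Galois representation}\label{ssec:galois}

We first recall some facts from \cite[Chapters II and III]{Ser}. Let $\iota\colon\Qalg\to\Qalg_\ell$ be an embedding. An algebraic Hecke character $\psi$ of $K$ of type $\nu$ gives a character $\psi_\iota\colon\Ga_K\to\Qalg_\ell^\times$, which sends a geometric Frobenius element at $\fp\nmid\ell\ff$ to $\iota\psi(\fp)$. It is Hodge--Tate, with weight $\nu(\sigma)$ at the embedding $\iota\sigma$ of $K$. (We give $\Q_\ell(-1)$ the Hodge--Tate weight $1$.) Every Hodge--Tate character of $\Ga_K$ arises in this way. Two such characters have the same type if and only if they agree on an open subgroup. Conjugating a character by an element of $\Ga$ translates its type on the right.

By assumption, an open subgroup of $\Ga_k$ acts on $V_\ell\otimes\Qalg_\ell$ as a sum of characters. They are Hodge--Tate by Faltings' theorem \cite{Fal}, and their types have weight $w$. Collecting the characters of the same type, we get
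\[ V_\ell\otimes\Qalg_\ell=\bigoplus_\nu V_{\iota,\nu}. \]
By the Mumford--Tate conjecture, these summands are the weight spaces of the Mumford--Tate torus. Consequently $T\otimes\Qalg_\ell$ is the sum of the $V_{\iota,\nu}$ with $\nu\neq0$, and $Z\otimes\Qalg_\ell$ is the algebra of its endomorphisms which act by a scalar on each summand. In particular, $T\otimes\Z_\ell$ is stable under $\Ga_k$.

\begin{lemma}\label{rational}
The dimension $m_\nu$ of $V_{\iota,\nu}$ does not depend on $\ell$ or $\iota$, and $m_{\tau\nu}=m_\nu$ for all $\tau\in\Ga$. If $m_\nu>0$, then the stabiliser of $V_{\iota,\nu}$ in $\Ga_k$ is $\Ga_K$, where $K=kF_\nu$. Almost all Frobenius elements of $\Ga_K$ have trace in $\iota(E_\nu)$ on $V_{\iota,\nu}$. The determinant of $V_{\iota,\nu}$ comes from an algebraic Hecke character of $K$ of type $m_\nu\nu$ with values in $E_\nu$.
\end{lemma}

\begin{proof}
Fix $\iota$. The group $\Ga_k$ permutes the summands by right translation of types, which gives the stabiliser. Choose an algebraic Hecke character $\psi$ of $K$ of type $\nu$. Then
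\[ V_{\iota,\nu}\cong\psi_\iota\otimes\iota(\omega) \]
for a representation $\omega$ of $\Ga_K$ over $\Qalg$ with finite image. The representation $V_\ell\otimes\Qalg_\ell$ is the sum of the representations of $\Ga_k$ induced from these, one for each $\Ga_k$-orbit of types.

Keep the pairs $(\psi,\omega)$ and form the same sum of induced representations with another embedding $\iota'\colon\Qalg\to\Qalg_{\ell'}$. Its Frobenius traces are the images under $\iota'$ of algebraic numbers which do not depend on $\iota'$. By Deligne's theorem \cite{Del74}, almost all Frobenius traces on $V_\ell$ are rational and independent of $\ell$. Therefore the new representation has the same traces as $V_{\ell'}\otimes\Qalg_{\ell'}$. Both are semisimple, so they are isomorphic. Thus $V_{\iota',\nu}\cong\psi_{\iota'}\otimes\iota'(\omega)$ for every $\iota'$.

For $\tau\in\Ga$ we have $\psi_{\iota\tau}=(\tau\psi)_\iota$, and $\tau\psi$ has type $\tau\nu$. Hence
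\begin{equation}\label{eq:twist}
V_{\iota\tau,\nu}=V_{\iota,\tau\nu}.
\end{equation}
This proves that $m_{\tau\nu}=m_\nu$. If $\tau$ fixes $\nu$, it shows that $(\tau\psi)_\iota\otimes\iota(\tau\omega)\cong\psi_\iota\otimes\iota(\omega)$. So the Frobenius traces of $\psi\otimes\omega$ lie in $E_\nu$, as do the values of the algebraic Hecke character $\psi^{m_\nu}\det\omega$.
\end{proof}

Let $\Sigma$ be the set of types $\nu\neq0$ with $m_\nu>0$.

\begin{proposition}\label{types-finite}
The two inequalities of Theorem~\ref{ThmB} hold. The set $\Sigma$ is contained in a finite set $\cS$ of non-zero types which depends only on $P$ and $d$.
\end{proposition}

\begin{proof}
Let $\nu_1,\dots,\nu_t$ represent the $\Ga$-orbits in $\Sigma$. Put $E_j=E_{\nu_j}$, $m_j=m_{\nu_j}$ and $K_j=kF_{\nu_j}$. Then $r=\sum_jm_j[E_j:\Q]$. Also $[K_j:\Q]\leq dr$, because $[K_j:k]$ is the length of an orbit of $\Ga_k$ in $\Sigma$.

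Let $\chi_j$ be the determinant character of Lemma~\ref{rational}. The character $\chi_j/\bar\chi_j$ has the non-zero type $\mu_j=m_j(2\nu_j-w)$ of weight zero. We have $E_{\mu_j}=E_j$. This field is therefore CM, and so it contains the values of $\chi_j/\bar\chi_j$. Put $P_j=P(\mu_j)\geq m_j$.

We compare the $P_j$ with the Hodge numbers. Fix $\sigma\in\Ga$. By the Hodge--Tate decomposition \cite{Fal}, the integers $\nu(\sigma)$, counted with multiplicities $m_\nu$, are the integers $p$, counted with multiplicities $h^{p,w-p}(H)$. Hence
\[ \sum_{\nu\in\Sigma}m_\nu\max\bigl(0,2\nu(\sigma)-w\bigr)=P(H). \]
Integrating over $\sigma$ and grouping the terms into orbits gives $\sum_jP_j=P(H)\leq P$.

Theorem~\ref{ThmA} now gives
\[ r\ll\sum_jP_j^3\log(2P)\log(2Pdr)\leq P^3\log(2P)\log(2Pdr). \]
The bound for $r$ follows from \eqref{eq:log}. Therefore $\log r\ll\log(2Pd)$, and Theorem~\ref{ThmA} also gives $\log\rd(E_j)\ll P\log(2Pd)$. By \eqref{eq:twist}, the group $\Gal(\Qalg_\ell/\Q_\ell)$ permutes the summands $V_{\iota,\nu}$ as its image in $\Ga$ permutes the types. Hence $Z\otimes\Q_\ell\cong\prod_jE_j\otimes\Q_\ell$ for every $\ell$. So $Z$ and $\prod_jE_j$ have the same root discriminant, and the bound for $\rd(Z)$ follows.

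Finally, $P_j$ and $[K_j:\Q]$ are bounded in terms of $P$ and $d$. So there are finitely many possibilities for $\mu_j$, and hence for $\nu_j$ and its conjugates.
\end{proof}

\subsection{Integral structures}

The field $k$ may have large discriminant, and $X$ may have bad reduction at all small primes. We therefore use Frobenius elements of an auxiliary field which does not depend on $X$.

\begin{lemma}\label{element}
There is a positive integer $N$, depending only on $P$ and $d$, with the following property. For every prime $\ell$ and every $\iota$ there is an element $g\in\Ga_k$ which acts on each $V_{\iota,\nu}$, for $\nu\in\Sigma$, by a scalar $t_\nu$, such that $t_\nu-1$ and $t_\nu-t_{\nu'}$ (for $\nu\neq\nu'$) divide $N$ in the ring of integers of $\Qalg_\ell$.
\end{lemma}

\begin{proof}
Fix a number field $F_0$ containing the reflex fields of all types in $\cS$. For each $\nu\in\cS$ fix an algebraic Hecke character $\psi_\nu$ of $F_0$ of type $\nu$. Fix two rational primes $q_1\neq q_2$ which split completely in $F_0$ and are prime to the moduli of these characters. Let $\fq_j$ be a prime of $F_0$ above $q_j$, and let $\phi_j\in\Ga_{F_0}$ be a geometric Frobenius element at $\fq_j$. These choices depend only on $P$ and $d$.

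As a representation of $\Ga_{kF_0}$, the space $V_{\iota,\nu}$ is $(\psi_\nu)_\iota\otimes\iota(\omega_\nu)$, where $\omega_\nu$ has finite image and dimension $m_\nu\leq P$. By Lemma~\ref{rational} and Chebotarev's theorem, the character of $\omega_\nu$ takes values in the number field generated by $E_\nu$ and the values of $\psi_\nu$. The eigenvalues of $\omega_\nu$ are thus roots of unity of bounded degree. So the image of $\omega_\nu$ is killed by an integer $e_0\geq1$ which depends only on $P$ and $d$.

Put $e=d!\,e_0$. Since $\Ga_{kF_0}$ has index at most $d$ in $\Ga_{F_0}$, it contains $\phi_j^{d!}$. If $\ell\neq q_j$, then $g=\phi_j^e$ acts on $V_{\iota,\nu}$ by the scalar $\iota\psi_\nu(\fq_j)^e$. By \eqref{eq:val}, for each $j$ the numbers $\psi_\nu(\fq_j)^e$, for $\nu\in\cS$, differ from each other and from $1$. They are integral away from $q_j$. It remains to choose $N$ such that, for $j=1,2$, each of the finitely many differences divides $N$ away from $q_j$. For a given $\ell$ we use an index $j$ with $q_j\neq\ell$.
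\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmB}]
By Proposition~\ref{types-finite}, only the finiteness statement remains. Consider the order $R=Z\cap\End_\Z(T)$ in $Z$. For a prime $\ell$, let $g$ be the element given by Lemma~\ref{element}. Its restriction to $T\otimes\Q_\ell$ lies in $Z\otimes\Q_\ell$ and preserves $T\otimes\Z_\ell$, so it belongs to $R\otimes\Z_\ell$. Since the $t_\nu$ are distinct, it generates an order of $Z\otimes\Q_\ell$, with discriminant $\pm\prod_{\nu\neq\nu'}(t_\nu-t_{\nu'})$. This holds for every $\ell$. Hence $\disc(R)$ divides $N^{r^2}$.

Thus the rank and the discriminant of $R$ are bounded, which leaves finitely many rings $R$. By the Jordan--Zassenhaus theorem there are finitely many possibilities for $T$ as an $R$-module. The Mumford--Tate group is a torus, so each eigenspace of $R$ in $T\otimes\C$ has a single Hodge type $(p,q)$. We have $p+q\in\{0,1\}$ and $\abs{p-q}\leq P$. Therefore each $R$-module gives rise to only finitely many Hodge structures.
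\end{proof}

\section{Brauer groups, surfaces and hyperk\"ahler varieties}\label{sec:appl}

\subsection{Brauer groups and N\'eron--Severi lattices}

We keep the notation of Section~\ref{sec:cm}, with $i=2$ and $P=2h^{2,0}(X)$. Let $M$ be a $\Ga_k$-stable $\Z_\ell$-lattice in $T\otimes\Q_\ell$. For $g$ as in Lemma~\ref{element}, the kernel of $g-1$ on $M\otimes\Q_\ell/\Z_\ell$ has order $\abs{\det(g-1)}_\ell^{-1}$. Hence
\begin{equation}\label{eq:inv}
\abs{(M\otimes\Q_\ell/\Z_\ell)^{\Ga_k}}\ \text{ divides }\ N^r.
\end{equation}
Put $S=\NS(\ov X)/\mathrm{tors}$. By the Lefschetz $(1,1)$-theorem, $H_\Q=S_\Q\oplus T_\Q$.

\begin{proof}[Proof of Corollary~\ref{CorB2}]
The Kummer sequence identifies the $\ell$-primary part of the maximal divisible subgroup of $\Br(\ov X)$ with $M\otimes\Q_\ell/\Z_\ell$, where $M=(H/S)\otimes\Z_\ell$; see \cite[Section~5.2]{OS}. The Galois module $M$ is isomorphic to a lattice in $T\otimes\Q_\ell$. Applying \eqref{eq:inv} at all primes, we see that the order of the invariant subgroup divides~$N^r$.
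\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorB1}]
Since $p_g>0$, the minimal model of $\ov X$ is unique and is defined over $k$. Passing to it changes neither $T$ nor $\abs{\disc(S)}$, and preserves the property of being of CM type. So we can assume that $\ov X$ is minimal. Then $K_X^2\geq0$. If $q$ is the irregularity, Noether's formula gives
\[ b_2=12(1-q+p_g)-K_X^2-2+4q\leq12p_g+10. \]
The group $\Ga_k$ acts on $S$ through a finite quotient, whose order is bounded in terms of $b_2$ by Minkowski's lemma. After increasing $d$ by a bounded factor, we can therefore assume that the action is trivial.

The lattices $S$ and $T$ are orthogonal complements in the unimodular lattice $H$. This gives a Galois equivariant isomorphism $S^\vee/S\cong T^\vee/T$. So the $\ell$-primary part of $T^\vee/T$ is contained in $(T\otimes\Q_\ell/\Z_\ell)^{\Ga_k}$. By \eqref{eq:inv}, the discriminant of $S$ divides $N^r$. There are finitely many lattices of bounded rank and discriminant \cite[Chapter~9, Theorem~1.1]{Cas}, which proves the second assertion.
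\end{proof}

\subsection{Proof of Theorem~\ref{ThmC}}

Let $k$ be the field of definition of $X$. Put $T=T^2(X)$ and $n=[E:\Q]$, and identify $E$ with a subfield of $\Qalg$. By Andr\'e's theorem \cite[Theorem~1.5.1]{And}, the motive of $H^2(\ov X)$ is abelian. So Hodge classes on its tensor powers are absolute Hodge \cite{DMOS}. In particular, $\Ga_k$ acts on $E$ by field automorphisms. Let $K$ be the fixed field of the kernel of this action. Then $[K:\Q]\leq dn$.

Over $K$, the Hodge structure $T_\Q$ is the realisation of a motive with an action of $E$. Its determinant over $E$ is a geometrically abelian motive of rank one over $E$, hence a potentially CM motive. By Deligne's theory of such motives \cite[Chapter~I, \S6]{Scha}, it is attached to an algebraic Hecke character $\chi$ of $K$ with values in $E$. In other words, if $T_\iota\subset T\otimes\Qalg_\ell$ is the subspace on which $E$ acts through $\iota$, then $\Ga_K$ acts on $\det T_\iota$ by $\chi_\iota$.

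Let $\mu$ be the type of $\chi$. It has weight zero and is fixed by $\Ga_E$. Fix $\iota$. For $\tau\in\Ga/\Ga_E$, the integer $\mu(\tau^{-1})$ is the Hodge--Tate weight of $\chi_{\iota\tau}=(\tau\chi)_\iota$ at the embedding $\iota$ of $K$. This is the sum of the Hodge--Tate weights of $T_{\iota\tau}$. Since $h^{2,0}=1$, the weights $1$ and $-1$ each occur once in $T\otimes\Qalg_\ell$, and all other weights are zero. The Beauville--Bogomolov form is Galois invariant, and its adjoint involution on $E$ is complex conjugation \cite{Zar}. It therefore makes the summands attached to complex conjugate embeddings of $E$ dual to each other. As $E$ is a CM field, the weights $1$ and $-1$ occur in different summands.

Thus the function $\tau\mapsto\mu(\tau^{-1})$ on $\Ga/\Ga_E$ takes each of the values $1$ and $-1$ exactly once, and vanishes elsewhere. It follows that $E_\mu=E$ and $P(\mu)=1$. Theorem~\ref{ThmA} gives $n\ll\log(2dn)$ and $\log\rd(E)\ll\log(2dn)$. By \eqref{eq:log}, both $n$ and $\log\rd(E)$ are $O(\log2d)$. Hermite's theorem gives the finiteness statement.\qed

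\end{document}
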